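\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Th}[Lem]{Theorem}
\newtheorem{Prop}[Lem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\bp}{\bar\phi}

\begin{document}
\title[Layering and roughening]{Layering transitions of an SOS film\break end at the roughening temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study thick solid-on-solid films on a van der Waals substrate, produced either by a small bulk field or by approaching a wetting transition. At every temperature above the roughening temperature, sufficiently thick films have no layering transition: the free energy is smooth, and there is a single translation invariant state, with exponentially decaying correlations. At every temperature below it there are infinitely many layering transitions. This proves, for the SOS model, the prediction of de Oliveira and Griffiths that layering transitions of high order terminate at the roughening temperature.
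\end{abstract}
\maketitle

\section{Introduction and results}

A film on a flat substrate is described by its thickness $\phi_x\in\{0,1,2,\dots\}$ above each site $x\in\Z^2$. In a finite box $\La$, with heights $\xi$ imposed outside, its solid-on-solid (SOS) energy is
\begin{equation}\label{H}
H_\La(\phi\mid\xi)=\sum_{\langle x,y\rangle\cap\La\ne\emptyset}|\phi_x-\phi_y|+\sum_{x\in\La}V(\phi_x),
\qquad V=W+hY .
\end{equation}
Configurations have weight $e^{-\beta H_\La}$, and $\Xi(\La,\xi)$ is the partition function. The substrate potential $W$ is strictly positive, tends to zero at infinity, and satisfies
\begin{equation}\label{W}
W(n+1)-2W(n)+W(n-1)=A\,n^{-p-2}\bigl(1+O(1/n)\bigr)
\end{equation}
for some $A,p>0$. Nonretarded van der Waals forces give $p=2$. Apart from positivity, nothing is required of $W$ at small heights, so it may include a contact term. The parameter $h>0$ measures the distance from complete wetting, in one of two ways.
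\begin{enumerate}
\item[(a)] \emph{Adsorption:} $Y(n)=n$, and $h$ is a bulk field.
\item[(b)] \emph{Wetting:} $Y(n)=-(n+1)^{-q}$ with $0<q<p$. There is no bulk field, and $h$ is the amplitude of an attraction of longer range.
\end{enumerate}
In both cases the minimum of $V$ recedes to infinity as $h\downarrow0$. The free energy
$$
f(\beta,h)=-\lim_{\La\uparrow\Z^2}|\La|^{-1}\ln\Xi(\La,0)
$$
is concave in $h$. We call $(\beta,h)$ a \emph{layering point} if $f$ is not differentiable in $h$ there. At such a point the coverage $\langle Y(\phi_0)\rangle$ jumps.

We next recall the roughening transition. Remove the wall and the potential, so that $\phi_x\in\Z$, and impose zero boundary conditions outside $(-n,n)^2$. There is $\beta_R\in(0,\infty)$ such that $\Var\phi_0$ stays bounded as $n\to\infty$ if $\beta>\beta_R$, and diverges if $\beta<\beta_R$; see \cite{BW,FS,AHPS}. We shall use the following part of the effective temperature gap theorem of \cite{Lam}.

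\bigskip\noindent{\bf Lammers' theorem: } Let $\beta<\beta_R$, and let $H_j$ be the average height over the sites with $\max(|x_1|,|x_2|)=j-1$. Then $\Var H_j\ge c\ln(n/j)$ for $n\ge8000$ and $1\le j\le n/8$, with a constant $c>0$.

\bigskip

In 1978, de Oliveira and Griffiths \cite{OG} predicted that the critical temperature of the $n$th layering transition tends to the roughening temperature as $n\to\infty$. Variational and renormalization group calculations support this \cite{We,Hu,NSS}, and it is part of the standard picture of multilayer adsorption \cite{PSW}. Alexander, Dunlop and Miracle-Sol\'e \cite{ADM}, having found layered states of an SOS interface at low temperature, asked where the transition lines end, and drew five possible phase diagrams. For the potentials \eqref{W} we locate the ends of the lines of high order.

\begin{Th}\label{main}
The following hold in both cases (a) and (b).

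(1) Let $0<\beta_0\le\beta_1<\beta_R$. There is $h_0>0$ such that $f$ is infinitely differentiable in $(\beta,h)$ on $[\beta_0,\beta_1]\times(0,h_0)$. At each point of this set there is exactly one translation invariant Gibbs state with finite mean height, and its correlations decay exponentially.

(2) Let $\beta>\beta_R$. There is a sequence $h_j\downarrow0$ such that every $(\beta,h_j)$ is a layering point.
\end{Th}

\noindent{\bf Remarks: }
\begin{enumerate}
\item The layering points therefore accumulate on the line $h=0$ exactly along the interval $\beta\ge\beta_R$. Fix $\beta_0<\beta_R$, and let $\beta_c(h)$ be the infimum of the $\beta\ge\beta_0$ for which some $(\beta,h')$ with $h'\le h$ is a layering point. Then $\beta_c(h)\to\beta_R$ as $h\downarrow0$.
\item Statement (1) is the main result. It covers the whole open rough phase, where no expansion is available. It also says more than that the jumps become small: below $h_0$ there are none.
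\item The proof uses the fact that $V$ is almost harmonic on the range of heights which the film visits. It does not cover the pure contact potential of \cite{ADM}, nor a hard wall with only a linear field. We do not settle the case $\beta=\beta_R$, or the nature of the end points.
\end{enumerate}

Rigorous results on layering have concerned low temperatures. For a hard wall and a bulk field they are due to Dinaburg and Mazel \cite{DM}, Cesi and Martinelli \cite{CM}, and Lebowitz and Mazel \cite{LM}. For the contact potential, Lacoin \cite{La} completed the picture of \cite{ADM} by constructing the whole sequence of transitions. In the rough phase, a Gaussian scaling limit has recently been obtained for the discrete Gaussian model without potential \cite{O1}. Lemma \ref{limit} below is a weak SOS counterpart of that result. Such a limit does not by itself exclude small jumps.

To exclude them we use a finite size criterion involving only torus partition functions (Lemma \ref{double}). It is the classical version of the purity doubling argument in the recent proof of the Haldane gap \cite{O2}; see also \cite{Gr}. The main work is to verify the criterion for a weak harmonic potential centred at an arbitrary real height. We first show that the film follows a slowly varying displacement of the potential as a continuous field would. We then show that a long sign cluster always carries a definite share of the height. Together these two facts rule out long clusters. Our tools are the lattice Gaussian inequalities of Regev and Stephens-Davidowitz \cite{RSD}, applied to Gaussian mixtures as in \cite{AHPS}, and the absolute value FKG inequality of Lammers and Ott \cite{LO}. Statement (2) is obtained by the chessboard method \cite{KS,Bi}.

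Section \ref{free} treats the interface without potential. Sections \ref{harm} and \ref{proofprop} treat harmonic potentials, and Sections \ref{thick} and \ref{proofth} return to \eqref{H}. Distances are measured in the supremum norm. Constants $C,c$ may depend on $W$, $Y$ and the compact range of inverse temperatures under consideration. They do not depend on the length scales, unless we say so.

\section{The free interface}\label{free}

Consider probability measures on a lattice in a Euclidean space, with weights
\begin{equation}\label{class}
\exp\Big(-\sum_i\beta_i|l_i|-\tfrac12Q\Big).
\end{equation}
Here $\beta_i\ge0$, the $l_i$ are linear forms, $Q$ is a nonnegative quadratic form, and $Q+\sum\beta_il_i^2$ is positive definite. For a linear form $X$ put $M(X)=\E e^X$ and $F(X)=\E\cos X$. A \emph{stiffening} of the measure is any combination of three operations: adding a nonnegative form to $Q$, increasing the $\beta_i$, and conditioning on a linear subspace.

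\begin{Lem}\label{rsd}
We have $F>0$, and for $\Phi=M$ or $\Phi=F$,
\begin{equation}\label{par}
\Phi(X+X')\Phi(X-X')\ge\Phi(X)^2\Phi(X')^2 .
\end{equation}
Stiffening decreases $M(X)$ and $\Var X$, and increases $F(X)$. Moreover $\ln M(X)\ge\frac12\Var X$.
\end{Lem}

\begin{proof}
Suppose first that all $\beta_i$ vanish. Complete the square for $M$, and use Poisson summation for $F$. Then $F>0$, and \eqref{par} and the monotonicity in $Q$ are Theorem 2.1 and Proposition 4.2 of \cite{RSD}. Proposition 3.3 of that paper shows that squares of linear forms are positively correlated.

In general, the identity
\begin{equation}\label{mix}
e^{-\beta|t|}=\frac{\beta}{\sqrt{2\pi}}\int_0^\infty\kappa^{-3/2}e^{-\beta^2/2\kappa-\kappa t^2/2}\,d\kappa
\end{equation}
writes the measure as a mixture of lattice Gaussians with forms $Q+\sum\kappa_il_i^2$. The mixed second derivatives of the logarithm of the density of $\kappa$ are $\frac14\Cov_\kappa(l_i^2,l_j^2)\ge0$. Thus the law of $\kappa$ satisfies the FKG inequality. Since $M_\kappa$ decreases and $F_\kappa$ increases with $\kappa$, the Cauchy--Schwarz and FKG inequalities give
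$$
\Phi(X+X')\Phi(X-X')\ge\bigl(\E\,\Phi_\kappa(X)\Phi_\kappa(X')\bigr)^2\ge\Phi(X)^2\Phi(X')^2 .
$$
Adding a form $Q'$ multiplies the density of $\kappa$ by a constant times $\E_\kappa e^{-Q'/2}$. This is a Gaussian average of values of $F_\kappa$, hence increasing in $\kappa$. So FKG gives the monotonicity in $Q$. By \eqref{mix}, increasing $\beta_i$ is a mixture of additions of forms, and conditioning on a subspace is a limit of such additions. The claim on variances follows by expanding $M(tX)$ at $t=0$. The last claim follows by iterating $M(X)\ge M(X/2)^4$.
\end{proof}

For a rectangle with free boundary, or a torus, $G$, let $\nu_G$ be the law of the gradient $\nabla\phi$ under the weight $\exp(-\beta\sum|\nabla\phi|)$. Let $Z^\nabla(G)$ be the sum of these weights with $\phi$ fixed at one site. We write $\bp_b$ for the average of $\phi$ over a set $b$. Under $\nu_G$ it is defined modulo $1$, and differences of averages are well defined. In defining $\nu_S$ for a square $S$, we adjoin the edges leaving its right and upper sides, which carry independent gradients. We put
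$$
J_i(S)=\sum_{x\in S}(\phi_{x+e_i}-\phi_x).
$$
If $b$ is a square of side $r$, then
\begin{equation}\label{diff}
\bp_{b+re_i}-\bp_b=r^{-2}\sum_{j=0}^{r-1}J_i(b+je_i).
\end{equation}

Gradients are the integer edge functions lying in a certain linear subspace. Hence, for disjoint squares $S$ in $G$, the measure $\nu_G$ is a stiffening of the product of the $\nu_S$ and of single edge laws $\propto e^{-\beta|j|}$ on the other edges. We call this comparison \emph{cutting}. It applies to zero boundary conditions as well. The single edge law has variance $v=v(\beta)$, and its logarithmic Laplace transform is at most $Ct^2$ for $|t|\le\beta/2$.

As a first application, let the sides of $G$ lie in $[L,4L]$, with $L\ge2$. The unit electric current from $x$ to $y$ writes $\phi_x-\phi_y=\sum\iota_e\nabla_e\phi$ with $|\iota_e|\le1$ and $\sum\iota_e^2\le C\ln L$. Cutting all edges and summing over $x,y$ gives
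\begin{equation}\label{osc}
\nu_G(\max\phi-\min\phi\ge t)\le L^Ce^{-\beta t/2}.
\end{equation}

\begin{Lem}\label{chi}
Let $\La$ be a square of side $L$, and $\chi_L=L^{-2}\Var J_1(\La)$ under $\nu_\La$. Then $\chi_L\to\chi=\inf_L\chi_L$, and
$$
\ln M(tJ_1(\La)/L)\to\chi t^2/2\qquad\text{for all real }t .
$$
If $\beta<\beta_R$, then $\chi=\chi(\beta)>0$.
\end{Lem}

\begin{proof}
Cut $\La$ into squares of fixed side $\rho$, leaving $O(\rho L)$ edges. This gives $\limsup\ln M(tJ_1/L)\le\chi_\rho t^2/2$. Since $\ln M(tJ_1/L)\ge\chi_Lt^2/2$, both limits follow.

In Lammers' theorem take $n=8j$. The variable $H_j$ is the mean of four averages over segments of $r=2j-2$ sites. Translate such a segment outwards by $r$, four times. It then lies where $\phi=0$, and each step changes its average by $\pm J_i(S)/r$ for a square $S$ of side $r$. By cutting, $c\le\Var H_j\le16\chi_r$.
\end{proof}

Now divide a square $\La$ of side $L=nr$ into $n^2$ \emph{blocks} $b$ of side $r$. Put $X_b=\bp_b-\bp_\La$. Let $Lu_b$ be the horizontal coordinate of the centre of $b$ relative to the centre of $\La$.

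\begin{Lem}\label{limit}
Suppose $\chi>0$ and fix $n$. Every sequence $r\to\infty$ has a subsequence along which, under $\nu_\La$, the pair $(X,\bp_\La\bmod1)$ converges in law to $(X'+\gamma u,\theta)$. Here $X',\gamma,\theta$ are independent, $\gamma$ is centred Gaussian with variance $\chi$, and $\theta$ is uniform.
\end{Lem}

\begin{proof}
By \eqref{diff}, H\"older's inequality and cutting, each exponential moment of $(J_1(\La)/L,X)$ stays bounded as $r\to\infty$. Along a subsequence this vector converges in law to some $(\gamma,X)$, and
$$
\ln M(tJ_1(\La)/L+g\cdot X)\to\Psi(t,g),\qquad\Psi(t,0)=\chi t^2/2 .
$$
By \eqref{par}, the function $\psi_g(t)=\Psi(t,g)-\chi t^2/2$ is convex. Applied to the arguments $(t,g)$ and $(t,-g)$, the same inequality gives $\psi_g+\psi_{-g}\le\Psi(0,2g)/2$. Two convex functions on the line whose sum is bounded above are both affine. So $\Psi(t,g)=\chi t^2/2+t\lambda(g)+\Psi(0,g)$. Convexity in $g$ for all $t$ forces $\lambda$ to be linear, and then $\lambda(g)=\Cov(\gamma,g\cdot X)$.

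To compute $\lambda$, let $S\subset\La$ be any square of side $r$. Cut $\La$ into $S$ and squares of side $\rho$. The covariance form after the cut, minus the form before it, is nonnegative definite. Its value at $J_1(\La)$ is at most $(\chi_\rho-\chi+o(1))L^2$, and its value at $J_i(S)$ is at most $CL^2$. After the cut, the covariance of $J_1(\La)$ and $J_i(S)$ is $\delta_{i1}\chi_rr^2$, by reflection symmetry. Since $\rho$ is arbitrary, the Cauchy--Schwarz inequality yields
$$
\Cov(J_1(\La),J_i(S))=\delta_{i1}\chi r^2+o(L^2),
$$
uniformly in $S$. By \eqref{diff}, $\lambda(g)=\chi\,g\cdot u$. The formula for $\Psi$ now says that $X'=X-\gamma u$ is independent of $\gamma$.

It remains to prove that $y=F(\sum g_b\bp_b)\to0$ whenever $\sum g_b=2\pi j$ with $j\in\Z\setminus\{0\}$. Assemble $N^2$ copies of $\La$ into a larger square. Use the coefficients $g$ in each copy of the last column, and $-g$ in each copy of the first. By cutting, the value of $F$ at the resulting form is at least $y^{2N}$. Apply what we have just proved to the larger square. In the limit the form has an independent Gaussian summand of variance $\chi(2\pi j)^2(N-1)^2$. Hence $\limsup y\le\exp(-\chi\pi^2j^2(N-1)^2/N)$, and we let $N\to\infty$.
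\end{proof}

The next lemma allows us to pay for a harmonic potential inside the blocks by a small increase of $\beta$. Let $\beta<\beta'$. Apply \eqref{mix} with $\eta=\beta'-\beta$ in place of $\beta$ on every edge. This represents a measure at $\beta'$ as a mixture of the corresponding measures at $\beta$, stiffened by $\sum\kappa_e(\nabla_e\phi)^2$.

\begin{Lem}\label{sprinkle}
Let $k\ge k_0(\beta,\beta')$ and fix $n$. Under $\nu_\La$ at $\beta'$, with probability tending to one as $r\to\infty$, the variables $\kappa$ satisfy
\begin{equation}\label{good}
\sum_e\kappa_e(\nabla_e\psi)^2\ge(kr)^{-2}\sum_b\sum_{x\in b}(\psi_x-\bar\psi_b)^2\qquad\text{for all }\psi .
\end{equation}
\end{Lem}

\begin{proof}
Given $\phi$, the $\kappa_e$ are independent. By \eqref{mix}, the conditional mean of $\exp(3\eta^2/8\kappa_e)$ is $2\exp(\eta|\nabla_e\phi|/2)$. Along a row or column of a block, $\E\exp(\frac\eta2\sum|\nabla_e\phi|)\le C^r$, as one sees by summing over signs and cutting. So, with probability tending to one, $\sum1/\kappa_e\le Cr$ along each of the $2n^2r$ rows and columns. Join any two sites of a block by a horizontal and a vertical segment, and apply the Cauchy--Schwarz inequality on each. Summing over pairs of sites gives $\sum_{x\in b}(\psi_x-\bar\psi_b)^2\le Cr^2\sum_{e\subset b}\kappa_e(\nabla_e\psi)^2$.
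\end{proof}

\section{Harmonic ensembles}\label{harm}

Let $U$ be a potential on $\Z$, possibly taking the value $+\infty$, with $\sum e^{-U}<\infty$. Let $\zeta(L_1,L_2)$ be the logarithm of the sum of the weights $\exp(-\beta\sum|\nabla\phi|-\sum U(\phi_x))$ on the torus with sides $L_1,L_2$. Since $e^{-\beta|j|}$ is a positive definite function, $e^{\zeta(L_1,L_2)}=\Tr\cT^{L_1}$ for a nonnegative definite transfer matrix $\cT$ acting on columns of length $L_2$. Define
\begin{gather*}
\sigma(L_1,L_2)=2\zeta(L_1,L_2)-\zeta(2L_1,L_2)\ge0,\qquad\sigma_L=\sigma(L,2L),\\
\delta(L)=4\zeta(L,L)-\zeta(2L,2L)=2\sigma(L,L)+\sigma_L .
\end{gather*}
These quantities do not change when a constant is added to $U$. They are small when the top eigenvalue dominates the trace.

The \emph{harmonic ensemble} with length $\ell\in\mathbb N$ and centre $a$ is the model with potential $U(j)=\frac12m^2(j-a)^2$, where $m=1/\ell$. We write $\zeta_a,\delta_a$ for its functions $\zeta,\delta$. In the rigid phase one expects two states to coexist at $a=1/2$. The following proposition will show that the rough phase behaves differently.

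\begin{Prop}\label{prop}
Let $0<\beta_0\le\beta_1<\beta_R$. There is an integer $k$ with the following property. For each $\ep>0$ there are integers $K,\ell_0$ such that
$$
\delta_a(K\ell)\le\ep
$$
for all $\beta\in[\beta_0,\beta_1]$, all $|a|\le1$ and all multiples $\ell\ge\ell_0$ of $k$.
\end{Prop}

Smallness at one scale propagates to larger scales, by the argument of \cite{O2}.

\begin{Lem}\label{double}
For any $U$ as above, $\sigma_L\le1/100$ implies $\sigma_{2L}\le27\sigma_L^2$ and $\delta(2L)\le33\sigma_L^2$.
\end{Lem}

\begin{proof}
Let $p_0\ge p_1\ge\dots$ be the eigenvalues of $\cT^{L_1}/\Tr\cT^{L_1}$, and $\sigma=\sigma(L_1,L_2)$. Then $e^{-\sigma}=\sum p_i^2\le p_0$, so that
\begin{equation}\label{top}
\sum_{i\ge1}p_i/p_0\le e^\sigma-1 .
\end{equation}
Therefore $\sigma(2L_1,L_2)\le2\ln\sum(p_i/p_0)^2\le3\sigma^2$ when $\sigma\le1/10$. In particular $\sigma(2L,2L)\le3\sigma_L^2$. The symmetry of $\zeta$ gives
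$$
\sigma(L,4L)+2\sigma(2L,L)=2\sigma(L,2L)+\sigma(2L,2L).
$$
Hence $\sigma(L,4L)\le3\sigma_L$, and so $\sigma(2L,4L)\le27\sigma_L^2$. Finally $\delta(2L)=2\sigma(2L,2L)+\sigma_{2L}$.
\end{proof}

\section{Proof of Proposition 3.1}\label{proofprop}

In this section $G$ is a square with free boundary or a torus, and $\mu$ is the harmonic ensemble on $G$ with centre $0$. For $A\subset G$, let $\mu^A$ be $\mu$ conditioned on $\phi=0$ on $A$. For a function $g$ on $G$ put
\begin{gather*}
\phi(g)=m^2\sum_xg(x)\phi_x,\qquad\|g\|^2=m^2\sum_xg(x)^2,\\
\cE(g)=\|g\|^2-\Var\phi(g),\qquad P(x,y)=m^2\,\E\,\phi_x\phi_y .
\end{gather*}
The measure $\mu$ is a stiffening of the product measure with $\beta=0$. Poisson summation at each site therefore gives
\begin{equation}\label{sub}
M(\phi(g))\le e^{\|g\|^2/2}.
\end{equation}
Thus $0\le P\le I$ as an operator, and $\cE\ge0$. We also have
\begin{equation}\label{dir}
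\cE(g)=m^2\sum_xg(x)^2\bigl(1-P1(x)\bigr)+\frac{m^2}2\sum_{x,y}P(x,y)\bigl(g(x)-g(y)\bigr)^2 .
\end{equation}
For a real valued Gaussian field, $\cE(g)\le C\sum(\nabla g)^2$. We shall prove that this remains nearly true for $\mu$.

We need the sign clusters of $\phi$. Given $\phi$, declare each edge $xy$ with $\phi_x\phi_y>0$ open with probability $1-e^{-2\beta\min(|\phi_x|,|\phi_y|)}$, independently. All other edges are closed. The joint weight of $\phi$ and the set $\omega$ of open edges is
\begin{equation}\label{prod}
\prod_xe^{-\beta\deg(x)|\phi_x|-m^2\phi_x^2/2}\prod_{xy\in\omega}\bigl(e^{2\beta\min(|\phi_x|,|\phi_y|)}-1\bigr)\mathbf 1_{\{\phi_x\phi_y>0\}} .
\end{equation}
A \emph{cluster} is a component of $\omega$, possibly a single site, together with its edges and its values of $|\phi|$. Formula \eqref{prod} has three consequences (compare \cite{LO}).
\begin{itemize}
\item Given $(|\phi|,\omega)$, the nonzero clusters have independent uniform signs.
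\item Given that a specified cluster with site set $A$ occurs, the configuration outside $A$ has law $\mu^A$.
\item The pair $(|\phi|,\omega)$ satisfies the FKG inequality under every $\mu^A$. Indeed, summing over signs contributes a factor $2$ for each component and a factor $1/2$ for each zero site. The number of components is supermodular in $\omega$, and each edge factor is log-supermodular.
\end{itemize}
In particular $\E\,\phi_x\phi_y=\E[\,|\phi_x\phi_y|;x\leftrightarrow y]$ is nonnegative, and it decreases when $\mu$ is replaced by $\mu^A$.

\begin{Lem}\label{resp}
Let $\beta=\beta_1$. There are $k$ and $C_1$ with the following property. Fix an integer $K$, and let $G=\La$ be the square of side $K\ell$. As $\ell\to\infty$ through multiples of $k$, we have $\cE(1)\to0$, and eventually
\begin{equation}\label{second}
|\La|^{-1}\sum_{x,y}P(x,y)|x-y|^2\le C_1\ell^2 .
\end{equation}
If $0\le g\le1$ has Lipschitz constant $1/(R\ell)$, then $\cE(g)\le C_1K^2/R^2+o(1)$, uniformly in $g$.
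\end{Lem}

\begin{proof}
Choose $\beta'\in(\beta_1,\beta_R)$, let $\chi=\chi(\beta')>0$, and take $k$ from Lemma \ref{sprinkle}. Use blocks of side $r=\ell/k$, so that $n=Kk$. Let $\hat\mu$ be the measure on $\Z^\La$ at $\beta'$ with the quadratic form
$$
m^2r^2\sum_b\bp_b^2=K^2\bp_\La^2+\|X\|^2 .
$$
Here $X$, and below $u$, are viewed as functions on $\La$ that are constant on blocks.

Pass to a subsequence as in Lemma \ref{limit}. Summing over integer shifts shows that the law of the gradient under $\hat\mu$ has a bounded density with respect to $\nu_\La$. It also shows that $(\bp_\La,X)$ converges in law. In the limit, $\bp_\La$ is Gaussian with variance $K^{-2}$, because $\theta$ is uniform. Given $X'$, the variable $\gamma$ is Gaussian with inverse variance $\chi^{-1}+\|u\|^2$. So the limits of $\phi(1)$ and $\phi(u)$ have second moments at least
$$
K^2=\|1\|^2\qquad\text{and}\qquad\frac{\|u\|^4}{\chi^{-1}+\|u\|^2}\ge\|u\|^2-\chi^{-1}.
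$$
By the bounded density, \eqref{good} holds under $\hat\mu$ with probability tending to one. When it holds, the law of $\phi$ given $\kappa$ is a stiffening of $\mu$. Lemma \ref{rsd} and Fatou's lemma give $\cE(1)\to0$ and $\limsup\cE(u)\le\chi^{-1}$.

Since $0\le I-P\le I$, we have $\|1-P1\|^2\le\cE(1)$. So the first term of \eqref{dir} tends to zero, uniformly for $|g|\le1$. Take $g=u$ in \eqref{dir}, and use $|x_1-y_1|\le K\ell|u(x)-u(y)|+\ell$ and $\sum_{x,y}P(x,y)\le|\La|$. Together with the same bound in the vertical direction, this proves \eqref{second}. The last claim follows from \eqref{dir} and \eqref{second}.
\end{proof}

Next suppose that $G$ is tiled by \emph{cells} $B$ of side $R\ell$, at least ten in each direction. Put
$$
g_B(x)=\min\bigl\{1,\ (3-\dist(x,B)/(R\ell))_+\bigr\}.
$$
Then $\|g_B\|^2\le49R^2$. Let $A_B(D)$ be the event that some cluster meeting $B$ reaches distance $DR\ell$ from $B$.

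\begin{Lem}\label{mass}
There are $c_0>0$ and $R_0$ such that the following holds for $\beta\in[\beta_0,\beta_1]$. If $R\ge R_0$ and $\cE(g_B)\le c_0R$ for all cells $B$, then for integers $D\ge30$,
\begin{equation}\label{arms}
\sum_B\mu(A_B(D))\le\frac{CR\ln^2R}D\;m^2\!\!\sum_{|x-y|\ge DR\ell/4}\!\!P(x,y).
\end{equation}
\end{Lem}

\begin{proof}
Fix $B$ and write $g=g_B$. For a cluster $\mathcal C$ put $\alpha_B(\mathcal C)=m^2\sum_{x\in\mathcal C}g(x)|\phi_x|$, and let $S_B=\sum_{\mathcal C}\alpha_B(\mathcal C)^2$. This is an increasing function of $(|\phi|,\omega)$, and it is the conditional mean of $\phi(g)^2$. By Jensen's inequality and \eqref{sub},
\begin{equation}\label{tails}
\E S_B^2\le CR^4,\qquad\E(S_B-\tau)_+\le C,\qquad\text{where }\tau=200R^2\ln R .
\end{equation}

We first show that pinning a long set lowers the variance. Let $A$ be a connected set which meets $B$ and reaches distance $R\ell$ from $B$. Let $\psi$ minimize $\|g-\psi\|^2+v^{-1}\sum(\nabla\psi)^2$ among the functions vanishing on $A$. For $\phi$ vanishing on $A$, the Euler--Lagrange equation gives
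$$
\phi(g)=\phi(\psi)+v^{-1}\sum_e\nabla_e\psi\,\nabla_e\phi .
$$
Now $\mu^A$ is a stiffening of the measure in which all site variables and all edge variables are independent. So the variance of $\phi(g)$ under $\mu^A$ is at most $\|\psi\|^2+v^{-1}\sum(\nabla\psi)^2$. This equals $\|g\|^2$ minus the minimum.

Within distance $R\ell$ of $B$, the set $A$ meets at least $R\ell$ columns, or at least $R\ell$ rows. Each of them contains a segment of $\ell$ edges, starting in $A$, on which $g=1$. Either $\psi\le1/2$ on the whole segment, or $\psi$ rises along it from $0$ to above $1/2$. In both cases the segment contributes at least $\min(1,v^{-1})/4\ell$ to the minimum. With $c_0=\min(1,v(\beta_0)^{-1})/16$ and $d=c_0R$, we obtain
\begin{equation}\label{pin}
\mu^A(S_B)\le\|g\|^2-4d .
\end{equation}

Let $\cF$ be a family of clusters whose site sets are of this kind. Suppose that $\cF$ is stable under adding sites and edges and raising values. We claim that
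\begin{equation}\label{claim}
\mu\bigl(\text{some }\mathcal C\in\cF\text{ with }\alpha_B(\mathcal C)^2\ge d\text{ occurs}\bigr)\ge\frac d\tau\,\mu(O),
\end{equation}
where $O$ is the increasing event that some member of $\cF$ occurs. Order all possible clusters by their number of edges plus the sum of their values, breaking ties in a fixed way. On $O$, let $\mathcal C^*$ be the last member of $\cF$ that occurs. Given $\mathcal C^*$, with site set $A$, the remaining configuration has law $\mu^A$ conditioned on a decreasing event. By FKG and \eqref{pin}, the conditional mean of $S_B-\alpha_B(\mathcal C^*)^2$ is at most $\|g\|^2-4d$. On the other hand, for large $R$, FKG, \eqref{tails} and the hypothesis give
$$
\E[\min(S_B,\tau)\mid O]\ge\E\min(S_B,\tau)\ge\|g\|^2-2d .
$$
Hence $\E[\min(\alpha_B(\mathcal C^*)^2,\tau)\mid O]\ge2d$, which implies \eqref{claim}.

Take two cells $B,B'$ at least $D/2$ cells apart. Apply \eqref{claim} at $B$ to the clusters meeting both cells. Then apply it at $B'$ to those among them with $\alpha_B^2\ge d$. We get
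$$
\Cov(\phi(g_B),\phi(g_{B'}))=\E\sum_{\mathcal C}\alpha_B(\mathcal C)\alpha_{B'}(\mathcal C)\ge\frac{d^3}{\tau^2}\,\mu(B\leftrightarrow B').
$$
On $A_B(D)$, the cell $B$ is connected to at least $D/2$ such cells $B'$. The supports of $g_B$ and $g_{B'}$ are at distance at least $DR\ell/4$, and each site lies in at most $49$ supports. Summing over $B$ and $B'$ gives \eqref{arms}.
\end{proof}

This lemma lets us pass from free boundary conditions to the torus.

\begin{Lem}\label{torus}
There is $C_2$ with the following property. For each $\ep>0$ there are $K_0,\ell_0$ such that
$$
\cE(g)\le\ep\|g\|^2+C_2\sum(\nabla g)^2
$$
for all $g\ge0$, all $\beta\le\beta_1$, all multiples $\ell\ge\ell_0$ of $k$, and every torus with sides at least $K_0\ell$.
\end{Lem}

\begin{proof}
By Lemma \ref{rsd} we may take $\beta=\beta_1$. Let $j$ be a large integer, and put $K=j^{20}$, $R=j^{14}$, $D=j^5$. Consider first the free square $\La$ of side $K\ell$, with $\ell$ large. Since $K^2/R^2=j^{12}$, Lemma \ref{resp} verifies the hypothesis of Lemma \ref{mass}. By \eqref{second} and \eqref{arms}, the average of $\mu(A_B(D))$ over the cells is at most $CR\ln^2R/D^3$. There are $j^6$ cells on a side. So the average of $\mu(B\leftrightarrow\partial\La)$ tends to zero as $j\to\infty$, where $\partial\La$ is the set of boundary sites of $\La$.

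Define
$$
\pi(z)=\frac{m^2}{|\La|}\sum_{x:\ x,x+z\in\La}\E[\phi_x\phi_{x+z};\,x\not\leftrightarrow\partial\La]\ \ge0 .
$$
By \eqref{second}, $\sum\pi(z)|z|^2\le C_1\ell^2$. Without the restriction $x\not\leftrightarrow\partial\La$, the sum $\sum\pi(z)$ would equal $1-\cE(1)/K^2$. The restriction removes at most $C_1/R^2$ from the terms with $|z|>R\ell$. From the other terms it removes at most
$$
K^{-2}\sum_B\E[S_B;\,B\leftrightarrow\partial\La]\le C\,\frac{R^2}{K^2}\sum_B\mu(B\leftrightarrow\partial\La)^{1/2},
$$
by \eqref{tails}. Choosing $j$ and then $\ell_0$ large, we obtain $\sum\pi(z)\ge1-\ep$.

Given the clusters meeting $\partial\La$, the rest of $\La$ has law $\mu^A$ for some $A\supset\partial\La$. Embed $\La$ in a torus with sides at least $2K\ell$. The same law is obtained on the torus by conditioning on $\phi=0$ on $A$. By FKG and translation invariance, the kernel of the torus satisfies $P(x,x+z)\ge\pi(z)$. Hence, on the torus and for $g\ge0$,
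$$
\Var\phi(g)\ge\|g\|^2\sum_z\pi(z)-\frac{m^2}2\sum_{z,x}\pi(z)\bigl(g(x+z)-g(x)\bigr)^2 .
$$
The proof is completed by $\sum_x(g(x+z)-g(x))^2\le2|z|^2\sum(\nabla g)^2$.
\end{proof}

We now prove the proposition, beginning with $a=0$. Consider the torus with sides $L_1=L$ and $L_2=2L$, where $L=K\ell$. Fix $R\ge R_0$ so large that $C_2\sum(\nabla g_B)^2\le c_0R/2$. This is possible because the sum is bounded by an absolute constant. Next take $\ep_1$ small, $K$ a large multiple of $10R$, and $\ell$ large. Lemma \ref{torus}, with $\ep_1$ in place of $\ep$, then gives $\cE(g_B)\le c_0R$.

On the torus $P1$ is a constant, at most $1$. So \eqref{dir} and Lemma \ref{torus}, applied to $g=1+\cos(2\pi x_i/L_i)$ for $i=1,2$, give
$$
m^2\sum_{|x-y|\ge L/40}P(x,y)\le C(\ep_1K^2+1).
$$
Put $D=K/10R$. A cluster of diameter at least $L/4$ meets at least $D$ cells, and $A_B(D)$ holds for each of them. By \eqref{arms},
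\begin{equation}\label{nolarge}
\mu(\text{some cluster has diameter}\ge L/4)\le C(R)(\ep_1+K^{-2})=:\ep_2 .
\end{equation}
We can make $\ep_2$ as small as we like.

Let $\mathcal K$ be the collection of signed clusters meeting the column $x_1=0$, and $\mathcal K'$ the same for the column $x_1=L/2$. By \eqref{prod}, the probability that $\mathcal K$ takes a given value with site set $A$ is $\mu(\phi=0\text{ on }A)$ times the product of the factors belonging to that value. The same formula holds for $\mathcal K'$, and for the pair when the two site sets are disjoint. Events of the form $\{\phi=0\text{ on }A\}$ are positively correlated. So on disjoint pairs, the joint law of $(\mathcal K,\mathcal K')$ dominates the product of its marginals. By \eqref{nolarge}, disjoint pairs have product measure at least $(1-\ep_2)^2$.

The heights $\xi,\xi'$ on the two columns are functions of $\mathcal K,\mathcal K'$. Their joint law is $\varrho(\xi,\xi')=\cT^{L/2}(\xi,\xi')^2/\Tr\cT^L$. Denote its marginal by $\varrho(\xi)$. Then
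$$
(1-\ep_2)^2\le\sum_{\xi,\xi'}\sqrt{\varrho(\xi,\xi')\varrho(\xi)\varrho(\xi')}\le\frac{\|\cT\|^{L/2}}{(\Tr\cT^L)^{1/2}} .
$$
Thus $p_0\ge(1-\ep_2)^4$, and $\sigma_L\le-8\ln(1-\ep_2)$ at $a=0$.

To treat the other centres, put
$$
\Gamma_a(L')=\zeta_a(L',L')-\lim_{j\to\infty}4^{-j}\zeta_a(2^jL',2^jL')=\sum_{j\ge0}4^{-j-1}\delta_a(2^jL').
$$
By Lemma \ref{double}, $\Gamma_0(2L)\le\sigma_L$ when $\ep_2$ is small. On any torus,
$$
\zeta_a-\zeta_0=\ln M(a\phi(1))-a^2\|1\|^2/2\ \in\ [-\cE(1)/2,\,0],
$$
by \eqref{sub} and Lemma \ref{rsd}. Use the upper bound on the torus of side $2L$, and the lower bound on the tori of side $2^{j+1}L$ with $j\to\infty$. By Lemma \ref{torus}, for any $\ep_3>0$ and all large $\ell$, we have $\cE(1)\le\ep_3\|1\|^2$ on the latter tori. Hence
$$
\delta_a(2L)\le4\Gamma_a(2L)\le4\sigma_L+8\ep_3K^2 .
$$
We choose $\ep_3$ after $K$. This proves Proposition \ref{prop}, with $2K$ in place of $K$. \qed

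\section{Thick films}\label{thick}

We return to \eqref{H}, with $h$ small. Let $N$ be a height at which $V$ is minimal. By \eqref{W}, the ratio $(W(n)-W(n+1))/(Y(n+1)-Y(n))$ is eventually decreasing and tends to zero. So $N\to\infty$ as $h\downarrow0$. For some $n_0$ independent of $h$, the function $V$ decreases on $[n_0,N]$ and increases on $[N,\infty)$, while $V-V(N)\ge c$ on $[0,n_0]$. For $|j|\le N/2$, the second difference of $V$ at $N+j$ is
$$
A'N^{-p-2}\bigl(1+O((1+|j|)/N)\bigr).
$$
Here $A'=A$ in case (a), and $A'=A(p-q)/(p+1)$ in case (b).

Given an integer $k$, let $\ell$ be the multiple of $k$ nearest to $(\beta A')^{-1/2}N^{1+p/2}$. Put
$$
m=1/\ell,\qquad w=\ln^3\ell,\qquad U(j)=\beta\bigl(V(N+j)-V(N)\bigr).
$$
For small $h$ we have $N\le\ell$. There are $a\in[-1,1]$, and $c>0$ independent of $h$, such that with $U_a(j)=\frac12m^2(j^2-2aj)$,
\begin{equation}\label{U}
|U(j)-U_a(j)|\le m^2\ell^{-c}\ \ (|j|\le2w),\qquad U(j)\ge\tfrac14m^2w^2\ \ (|j|\ge w).
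\end{equation}
In particular $U\ge-m^2$. These bounds hold with room to spare. They therefore persist, with the same $N,\ell,a$, in a neighbourhood of $(\beta,h)$.

On a torus $T$ we use the potential $U(\phi_x-N)$. In case (b) it is bounded, so we impose a \emph{ceiling} $\phi\le t$, and for uniformity we do so in both cases. The configurations whose gradient lies in a set $E$ have total weight at most
\begin{equation}\label{up1}
(t+1)e^{m^2|T|}Z^\nabla(T)\,\nu_T(E).
\end{equation}
Those with $|\phi_x-N|\ge w$ at every site have total weight at most
\begin{equation}\label{up2}
(t+1)e^{-m^2|T|w^2/4}Z^\nabla(T).
\end{equation}

\begin{Lem}\label{window}
Let the sides of $T$ lie in $[L,4L]$, where $L\ge\ell$. The configurations with $|\phi_x-N|\le w$ at every site have total weight at least
\begin{equation}\label{low}
Z^\nabla(T)\exp(-Cm^2|T|\ln^2\ell).
\end{equation}
Raising the ceiling from $L^3$ to $(2L)^3$ changes the logarithm of the partition function by at most $\exp(-wL^2/\ell^2)$.
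\end{Lem}

\begin{proof}
Let $L\le\ell^2$. By \eqref{osc}, gradients with oscillation at most $C\ln\ell$ have $\nu_T$-probability at least $1/2$. Fix the height at one site to be $N$. Then $U\le Cm^2\ln^2\ell$ everywhere, and \eqref{low} follows.

If $L>\ell^2$, divide $T$ into rectangles with sides in $[\ell^2,2\ell^2]$, and do the same in each. There are at most $2m^2|T|$ edges between rectangles, and each costs at most $C\ln\ell$. Also $Z^\nabla(T)$ is at most $C^{m^2|T|}$ times the product of the $Z^\nabla$ of the rectangles. This gives \eqref{low} again.

A configuration with maximum above $L^3$ either has oscillation above $L^3/2$, or has all its heights above $N+w$. Bound the first kind by \eqref{osc} and \eqref{up1}, and the second by \eqref{up2}. Dividing by \eqref{low} gives the last claim.
\end{proof}

The torus measures are reflection positive in the lines between sites. We recall the chessboard estimate \cite{Bi}. Tile $T$ by equal squares, with an even number in each direction. Let $E$ be an event in one square. Its \emph{dissemination} is the event that the reflected copy of $E$ occurs in every square. Let $z(E)$ be the probability of the dissemination, raised to the inverse of the number of squares. Then $z$ is subadditive, and the copies of $E$ in $j$ given squares all occur with probability at most $z(E)^j$.

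Fix an integer $L_0\ge\ell$, and put $L_j=2^jL_0$. Let $\mu_j$ be the Gibbs measure of \eqref{H} on the square torus of side $L_j$, with ceiling $L_j^3$, and let $Z_j$ be its partition function.

\begin{Lem}\label{states}
For small $h$, the means $\mu_j(\phi_0)$ are bounded and $-L_j^{-2}\ln Z_j\to f$. If $f$ is differentiable in $h$ at $(\beta,h)$, there is exactly one translation invariant Gibbs state with finite mean height. This state is mixing, and it is the limit of $\mu_j$. On an interval of differentiability it depends continuously on $h$.
\end{Lem}

\begin{proof}
Constants in this proof may depend on $h$ and $L_0$. Put $L=L_j$, and tile the torus by squares of side $\rho=L_i$ with $i<j$. Suppose that $\phi_0\ge N+w+t$. In the square containing $0$, either all heights are at least $N+w$, or $\sum|\nabla\phi|\ge t$. By \eqref{up2} and \eqref{low}, the first event has $z\le C\rho^3e^{-c\rho^2}$. The second has $z\le C\rho^3e^{C\rho^2-\beta t/2}$, as one sees by extracting half of the gradient energy. Take the largest available $\rho$ with $C\rho^2\le\beta t/4$. We get
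$$
\mu_j(\phi_0\ge N+w+t)\le Ce^{-c\min(t,L^2)},
$$
and the sum over $t\le L^3$ is bounded.

Consequently, with probability at least $1/2$, the heights on a given row and column sum to at most $CL$. Resetting them to zero shows that $Z_j\le e^{CL}\Xi(\La,0)$, where $\La$ is the complementary square. Conversely $Z_j\ge e^{-CL}\Xi(\La,0)$, because heights above $L^3$ contribute less than half of $\Xi(\La,0)$. This proves the convergence to $f$. Limit points of $\mu_j$ are translation invariant Gibbs states with finite mean.

Let $\mu$ be any such state. Changing the boundary condition from $\xi$ to $0$ changes $\ln\Xi$ by at most $\beta$ times the sum of $\xi$ over the boundary edges. The DLR equations and Jensen's inequality therefore give
$$
f(\beta,h')\le f(\beta,h)+\beta(h'-h)\mu(Y(\phi_0))\qquad\text{for all }h'>0 .
$$
So $\beta\mu(Y(\phi_0))=\partial_hf$ when the derivative exists. By FKG, the measures with zero boundary conditions increase to the minimal Gibbs state. That state is translation invariant, and it is extremal, hence mixing. Since $Y$ is strictly increasing, equality of the means of $Y$ forces $\mu$ to be the minimal state. Finally, the minimal state decreases with $h$. So the mean heights are locally bounded in $h$, and continuity follows from uniqueness.
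\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofth}

We first prove (1). Take $k$ and $K$ from Proposition \ref{prop} with $\ep=1/200$. Define $\ell$ as in Section \ref{thick}, and put $L_0=K\ell$. As $h\downarrow0$, we have $\ell\to\infty$ uniformly in $\beta\in[\beta_0,\beta_1]$.

On the square tori of sides $L_0$ and $2L_0$, compare two partition functions: that of $U$ with ceiling $L_0^3$, and that of $U_a$ on all of $\Z$. Both are at least $Z^\nabla e^{-CK^2\ln^2\ell}$, by \eqref{low}, whose proof uses only \eqref{U}. A configuration with $|\phi_x-N|>2w$ at some site either has oscillation above $w$, or has $|\phi_x-N|\ge w$ at every site. By \eqref{osc}, \eqref{up1} and \eqref{up2}, these configurations have total weight at most $Z^\nabla e^{-cw}$ for large $\ell$. For $U_a$, one replaces the factor $t+1$ in these bounds by $\sum e^{-U_a}\le C\ell$. Since $w=\ln^3\ell$, this weight is negligible. On the remaining configurations the two energies differ by at most $4K^2\ell^{-c}$.

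So the ratio of the two partition functions tends to one. For small $h$, the film with ceiling $L_0^3$ therefore satisfies
$$
\sigma_{L_0}\le\delta(L_0)\le1/100 .
$$

Let $s_j$ be the value of $\sigma_{L_j}$ with ceiling $L_j^3$. As long as $s_j\le1/100$, Lemmas \ref{double} and \ref{window} give
$$
s_{j+1}\le27s_j^2+3e^{-4^jw}.
$$
For large $w$, induction yields $s_j\le2^{-2^j}/50$. The same two lemmas then give
\begin{equation}\label{fast}
|4\ln Z_j-\ln Z_{j+1}|\le Ce^{-cL_j},
\end{equation}
with constants now depending on $L_0$. All these bounds hold, with the same $L_0$, in a neighbourhood of $(\beta,h)$.

The functions $f_j=-L_j^{-2}\ln Z_j$ converge to $f$ by Lemma \ref{states}. Because of the ceiling, their derivatives of order $i$ in $(\beta,h)$ are at most $C_iL_j^{Ci}$. By \eqref{fast}, $f_{j+1}-f_j$ is uniformly exponentially small. The interpolation inequalities for derivatives show that $\sum_j(f_{j+1}-f_j)$ converges with all its derivatives on a smaller neighbourhood. Hence $f$ is infinitely differentiable, and Lemma \ref{states} gives the uniqueness of the state.

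Let $\lambda_0\ge\lambda_1\ge\dots$ be the eigenvalues of the transfer matrix of $\mu_j$. By \eqref{top}, the bound on $s_{j-1}$ and Lemma \ref{window},
$$
\sum_{i\ge1}(\lambda_i/\lambda_0)^{L_j/2}\le Ce^{-cL_j}.
$$
So $\lambda_1/\lambda_0\le e^{-c}$ for all large $j$. Let $F_1,F_2$ be bounded local functions whose supports are separated by a horizontal or vertical strip of width $d$. The trace formula gives
$$
|\Cov_{\mu_j}(F_1,F_2)|\le C\|F_1\|_\infty\|F_2\|_\infty e^{-cd}+o(1).
$$
Letting $j\to\infty$ completes the proof of (1).

\medskip

We turn to (2). The first step transfers rigidity from zero boundary conditions to free ones.

\begin{Lem}\label{rigid}
Let $\beta>\beta_R$, and let $\La$ be a square of side $r$. Then
$$
y=\liminf_{r\to\infty}\nu_\La(\cos2\pi\bp_\La)>0,\qquad\text{and}\qquad\chi(\beta)=0 .
$$
\end{Lem}

\begin{proof}
Choose $\beta''\in(\beta_R,\beta)$. At $\beta''$, let $v$ be the single edge variance, and let $v_0<\infty$ bound the variance of a height in all boxes with zero boundary conditions. Take an integer $k\ge k_0(\beta'',\beta)$ with $k^2\ge12v$. Let $\mu$ be the harmonic ensemble on $\La$ at $\beta''$, with centre $0$ and $\ell=kr$. Then $\|1\|^2=k^{-2}$. Let $o$ be a central site of $\La$.

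For an integer $t>0$, the law of $\phi-t$ is $\tilde\mu=e^{-t\phi(1)-t^2/2k^2}\mu$. We bound $\mu(\phi_o\ge2t)=\tilde\mu(\phi_o\ge t)$ by distinguishing two cases.

Suppose first that the cluster of $o$ does not meet $\partial\La$, and condition on the clusters that do. The remaining law is some $\mu^A$ with $A\supset\partial\La$, tilted by a decreasing function. By the ordinary FKG inequality, Lemma \ref{rsd} and Chebyshev's inequality, this case contributes at most $v_0/t^2$.

Otherwise the cluster of $o$ is positive, and its site set $A$ meets at least $r/3$ columns, or at least $r/3$ rows. Given this cluster, the $\mu$-mean of $e^{-t\phi(1)}$ is at most its mean under $\mu^A$. Under $\mu^A$, the part of $\phi(1)$ coming from these lines is a combination of at most $r^2$ gradients, with coefficients at most $m^2r$ in size. Compare with independent site and edge variables. For large $r$, the logarithm of the mean is at most $t^2/3k^2+vt^2/k^4$. So this case contributes at most $e^{-t^2/12k^2}$.

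By symmetry, $\phi_o$ is tight under $\mu$ as $r\to\infty$. So is $\bp_\La$, by \eqref{sub}. Let $\nu'$ be $\nu_\La$ at $\beta''$, stiffened by the form $m^2\sum(\phi_x-\bp_\La)^2$. Its density with respect to the law of the gradient under $\mu$ is bounded, uniformly in $r$. Hence $X=2\pi(\bp_\La-\phi_o)$ is tight under $\nu'$. For some $j$ and all large $r$ we thus have $F(2^{-j}X)\ge1/2$ under $\nu'$. By \eqref{par}, $F(X)\ge2^{-4^j}$.

By Lemma \ref{sprinkle} with $n=1$, the measure $\nu_\La$ at $\beta$ is a mixture in which stiffenings of $\nu'$ have weight tending to one. The other components have $F>0$. So $y\ge2^{-4^j}$. Lemma \ref{limit} now shows that $\chi(\beta)$ cannot be positive.
\end{proof}

Tile a torus $T$ by blocks $b$ of large side $r$, and let $n_T$ be their number. Put
$$
\Theta(x)=\sum_{j\in\Z}e^{-\pi(x+j)^2}=\sum_{j\in\Z}e^{-\pi j^2}\cos2\pi jx .
$$
Adjoin to the gradient one variable $\vartheta_b\in\bp_b+\Z$ for each block, with weight $e^{-\pi\vartheta_b^2}$. The resulting measure is of the form \eqref{class}, and
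$$
M\Big(\pi\sum_b\vartheta_b\Big)=e^{\pi n_T/4}\;\frac{\nu_T\bigl(\prod_b\Theta(\bp_b-\frac12)\bigr)}{\nu_T\bigl(\prod_b\Theta(\bp_b)\bigr)} .
$$
By cutting, the last ratio is at most the $n_T$th power of its value for a single free block. In the Fourier expansion for one block all terms have $F>0$. So that value is at most $1-2e^{-\pi}y/\Theta(0)$ for large $r$, by Lemma \ref{rigid}. Since $\Theta$ is continuous and maximal at $0$, there are $c_1,d>0$, independent of $r$, such that
\begin{equation}\label{half}
\nu_T\bigl(\dist(\bp_b,\Z+\tfrac12)\le d\text{ for all }b\bigr)\le(1-c_1)^{n_T}.
\end{equation}

Let $n$ be even. Consider the overlapping squares of $n\times n$ blocks placed at the points of $(nr/2)\Z^2$. Call such a square \emph{good with label} $j\in\Z$ if all its block averages lie in $(j-\frac12,j+\frac12)$, and \emph{bad} if it is good for no $j$. Overlapping good squares have the same label. In a bad square, either all block averages are within $d$ of $\Z+\frac12$, or the averages of two adjacent blocks differ by at least $d/2n$.

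By \eqref{half}, the first event has $z\le(1-c_1)^{n^2}$ under $\nu_T$. The second is a union of at most $4n^2$ events, one for each ordered pair of adjacent blocks. For each of them, \eqref{diff}, H\"older's inequality and cutting give
$$
z\le e^{-td/2n}M(tJ_1(b)/r)\qquad(t>0),
$$
where $M$ refers to a single free block. As $r\to\infty$ this factor $M$ tends to one, because $\chi=0$. Choosing $n$, then $t$, then $r$, we make the sum of all these values of $z$ as small as we wish.

All these events depend only on the gradient. Take $k=1$ in Section \ref{thick}, and let $L_0\ge\ell$ be a multiple of $2nr$. By \eqref{up1} and \eqref{low}, passing from $\nu_T$ to the measure $\mu_j$ of the film multiplies each $z$ by at most $2\exp(Cm^2n^2r^2\ln^2\ell)$, for large $j$. This factor is below $3$ for all $h$ less than some $h_1>0$.

The squares form four tilings of the torus. So any $i$ given squares are all bad with probability at most $z^{i/4}$, where $z$ is as small as we wish. If two squares are not good with the same label, then either one of them is bad, or they are separated by bad squares. The Peierls argument on the torus \cite{KS,Bi} now shows that any two given squares are good with the same label with $\mu_j$-probability at least $9/10$.

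Suppose that $f(\beta,\cdot)$ were differentiable on some interval $(0,h_2)$ with $h_2\le h_1$. The state of Lemma \ref{states} is the limit of $\mu_j$, and it is mixing. So the squared probabilities of the labels sum to at least $9/10$, and one label $j_0$ has probability at least $9/10$. By continuity in $h$, this label is the same throughout $(0,h_2)$. The density of sites with $\phi_x\le j_0$ is then bounded below by a constant $c_2>0$ independent of $h$.

On the other hand, for small $h$, we have $U(\phi_x-N)\ge c_3>0$ at these sites, with $c_3$ independent of $h$. As in \eqref{up1} and \eqref{low}, the $\mu_j$-probability that they make up a fraction at least $c_2/2$ of the torus is at most
$$
(L_j^3+1)\exp\bigl(-(c_2c_3/2-Cm^2\ln^2\ell)L_j^2\bigr).
$$
For small $h$ this tends to zero as $j\to\infty$, a contradiction. So every interval $(0,h_2)$ contains a layering point. This completes the proof of Theorem \ref{main}. \qed

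\end{document}
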